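\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}\renewcommand{\P}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}\newcommand{\cZ}{\mathcal Z}\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mot}{Mot}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\pardeg}{pardeg}\DeclareMathOperator{\rk}{rk}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
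\newtheorem{dfn}{Definition}[section]
\newtheorem{rmk}{Remark}[section]

\begin{document}

\begin{center}
{\LARGE\bf Exceptional characters of Kummer covers}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study algebraic cycles on the covers obtained from a complex projective variety by adjoining the $m$-th roots of finitely many rational functions. We show that, in every codimension and outside a finite set of exceptional characters, all algebraic classes are supported over one fixed divisor. The same holds for motivated classes, whose number is governed by finitely many torsion cosets of characters. In particular the Picard number of the cover is a quasi-polynomial in $m$. Finally, we prove the Hodge conjecture in codimension two for Jacobians of abelian covers of the line with an arbitrary fixed branch locus and degree prime to a fixed integer.
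\end{abstract}

\section*{Introduction}

The Fermat variety of degree $m$ is obtained from a hyperplane by extracting $m$-th roots of the coordinates. Its primitive cohomology splits into one dimensional eigenspaces, and its Hodge cycles are described by an arithmetic condition on the characters \cite{Sh79}. For surfaces the answer is uniform in $m$: there are a few infinite families of Hodge characters, and a finite exceptional set \cite{Ao}. Monomial coverings carry this description to Delsarte surfaces \cite{Sh86}. Pastrana and Villaflor \cite{PV} proved a finiteness theorem of this kind for Klein varieties of each dimension, and pointed out that the corresponding statement was missing for Fermat varieties of higher dimension. The algebraicity of the Hodge classes on these varieties now follows from the theorem on CM abelian varieties in \cite{OA1}.

All these results rest on complex multiplication, which is lost when the hyperplane is replaced by another variety. In this article we show that the finiteness survives for every variety and every codimension.

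Let $X$ be a smooth connected complex projective variety and $D$ a simple normal crossings divisor. Let $f=(f_1,\dots,f_k)$ be units on $U=X\setminus D$, multiplicatively independent modulo constants. The \emph{Kummer cover} $X_m$ is the normalization of $X$ in
$$U_m=\{(x,z)\in U\times\Gm^k:\ z_a^m=f_a(x)\text{ for all }a\}.$$
It has quotient singularities and an action of $\mu_m^k$. For instance, if $X=\{F=0\}$ is a smooth hypersurface transversal to the coordinate strata and the $f_a$ are the affine coordinates, then $X_m=\{F(x_0^m,\dots,x_k^m)=0\}$. We have the spectral decomposition
$$H^{2c}(X_m,\C)=\bigoplus_{\alpha\in(\Q/\Z)^k,\ m\alpha=0}H^{2c}(\alpha),$$
where $H^{2c}(\alpha)$ does not depend on $m$.

Let $\Mot^c(\alpha)\subseteq H^{2c}(\alpha)$ be the part spanned by the motivated classes of Andr\'e \cite{An}. Every algebraic class is motivated, and every motivated class is a Hodge class. The three notions agree for $c=1$, the last two agree on abelian varieties and products of curves, and the first two agree under the Lefschetz standard conjecture. A \emph{torsion coset} is a set $\tau+S\subseteq(\Q/\Z)^k$, where $S$ is the image of a subspace of $\Q^k$. Our main result is the following.

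\begin{thm}\label{thmA}
For every $(X,D,f)$ and every $c$ the following hold.
\begin{itemize}
\item[(i)] There are a finite set $\cE\subset(\Q/\Z)^k$ of exceptional characters and a divisor $Z\subset X$ such that, for $\alpha\notin\cE$, every class in $\Mot^c(\alpha)$ is supported on the preimage of $Z$. The divisor $Z$ is the union of $D$ and finitely many level sets of non-trivial monomials in $f_1,\dots,f_k$.
\item[(ii)] The function $\alpha\mapsto\dim\Mot^c(\alpha)$ is a $\Z$-linear combination of the indicator functions of finitely many torsion cosets.
\end{itemize}
\end{thm}

For Fermat varieties, (ii) says that in each dimension the Hodge characters of all degrees form a Boolean combination of finitely many torsion cosets. Its isolated points give a finite exceptional set, as asked for in \cite{PV}. In that case Hodge numbers alone detect the cycles. In general an eigenspace has several Hodge types, and the existence of a cycle in it depends on periods. We deduce Theorem \ref{thmA} from a statement about generic characters.

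\begin{thm}\label{thmB}
Let $U$ be a smooth quasi-projective complex variety, $f:U\to\Gm^k$ a proper morphism and $c\ge0$. There are finite sets $\Sigma_0\subset\Gm^k$ and $\cV\subset\Z^k\setminus\{0\}$ with the following property. If $\langle\alpha,v\rangle\ne0$ in $\Q/\Z$ for all $v\in\cV$, then every motivated class in the $\alpha$-eigenspace of $H^{2c}(U_m,\C)$ is supported on the preimage of $\Sigma_0$.
\end{thm}

Betti and Hodge numbers of abelian covers are known to be polynomial periodic \cite{SA,Bu}. We obtain the same property for cycles.

\begin{cor}\label{corC}
There is an integer $N$ such that, for all $m$, every algebraic class on $X_m$ is the sum of one pulled back from $X_{\gcd(m,N)}$ and one supported over a fixed divisor of $X$. The same holds for motivated classes, and in each codimension their rank has the form
$$\sum_{i\,:\,e_i\mid m}a_i\,m^{d_i}$$
for finitely many fixed integers $a_i,d_i,e_i$. In particular the Picard number of $X_m$ has this form for all $m\ge1$.
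\end{cor}

Divisors in one variable towers have been studied through Mordell--Weil groups by Stiller, Fastenberg, Ellenberg and Ulmer \cite{St,Fa,El,Ul}. The closest earlier result we know is the recent theorem of \cite{MW} that the points of an abelian variety over $\C(t)$ in the Kummer tower are all defined at a finite level. Neither it nor \cite{OA1} is used below. In codimension two we get new cases of the Hodge conjecture.

\begin{cor}\label{corD}
Every motivated class in $H^4(X_m,\Q)$ is algebraic modulo motivated classes pulled back from $X_{\gcd(m,N)}$. For every finite set $B\subset\P^1(\C)$ there is an integer $N_B$ such that, if $C\to\P^1$ is an abelian cover branched only over $B$ and of degree prime to $N_B$, then the Hodge conjecture holds in codimension two for all powers of the Jacobian of $C$.
\end{cor}

For Hodge generic branch points the conjecture is proved in all codimensions in \cite{OA2}. Here $B$ is arbitrary. We do not give effective values of $N$ or $N_B$, and we say nothing about Hodge classes which are not motivated.

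The proof is $p$-adic. Modulo $p$, the contiguity relations identify the eigenspaces of many characters with a single vector space. The Frobenius map into this space does not depend on the character, but the Hodge filtration does. A motivated class must stay in $F^c$ under all iterates of Frobenius, and we force it to vanish by prescribing the base $p$ digits of a Galois conjugate of its character. The $p$-adic continuity of Frobenius in the character is Dwork's Boyarsky principle \cite{Dw}. The description of contiguity by Mellin transforms is due to Loeser and Sabbah \cite{LS}, and obstructions modulo $p^2$ were used for Manin--Mumford problems by Raynaud \cite{Ra}.

The article is organized as follows. In Section \ref{s1} we put the eigenspaces into algebraic families. In Section \ref{s2} we construct a family of homomorphisms between eigenspaces on which the Hodge filtration moves enough. Section \ref{s3} contains the argument with Frobenius. We prove Theorem \ref{thmB} in Section \ref{s4}, and the remaining statements in Section \ref{s5}.

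\section{Families of eigenspaces}\label{s1}

In this section we fix our conventions and describe the contiguity relations.

Let $\cG$ be Nori's motivic Galois group over $\C$. It acts on the Betti cohomology of all varieties, with or without supports, compatibly with pull-backs, long exact sequences, products and duality. On subquotients of the cohomology of smooth projective varieties it acts semisimply, and for $Y$ smooth and projective the invariants of $H^{2c}(Y,\Q(c))$ are the motivated classes \cite{An}, \cite[Chapter 10]{HM}. We call \emph{motivated} any invariant class, allowing complex coefficients and omitting Tate twists. By weights and semisimplicity, the motivated classes on a smooth variety are the restrictions of those on a smooth compactification.

\begin{lemma}\label{cris}
Let $W$ be the Witt ring of an algebraically closed field of characteristic $p$, and $Y/W$ smooth and projective. The de Rham component $z$ of a rational motivated class of codimension $c$ on the geometric generic fibre lies in $F^cH^{2c}_{\rm dR}(Y/W)[1/p]$, and the crystalline Frobenius satisfies $\Phi z=p^cz$.
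\end{lemma}

\begin{proof}
The $p$-adic comparison isomorphisms respect cycle classes, products, pull-backs and duality \cite[Appendix]{Ts}. Hence they respect the Lefschetz involution and motivated classes. The \'etale component of $z$ is fixed by the Galois group of a finite extension of $W[1/p]$. This extension is totally ramified, so the crystalline comparison over it gives the claim.
\end{proof}

Let $Y$ be a smooth quasi-projective variety with a morphism $f:Y\to T=\Gm^k$, and put $\nabla_\sigma=d+\sum\sigma_a\,df_a/f_a$. For $s\in\Q^k$ let $\cL_s$ be the local system of $\nabla_s$, on $T$ or on $Y$, and let $H^i(Y,s)$ be its cohomology on $Y$. If $s$ has order $m$ modulo $\Z^k$, multiplication by $f^s$ identifies $H^i(Y,s)$ with an eigenspace of $H^i(Y_m,\C)$. So it is a representation of $\cG$. The automorphisms of the coefficient field $\C$ permute the \emph{conjugates} $H^i(Y,as)$, $a\in(\Z/m)^\times$, and respect motivated classes.

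Choose a smooth projective compactification $\bar Y$ with simple normal crossings boundary $D=\sum D_i$, and let $v_i\in\Z^k$ be the vector of orders of $f$ along $D_i$. For $E=\sum e_iD_i$ put
$$K(\sigma,E)=\big(\Omega^\bullet_{\bar Y}(\log D)(E),\nabla_\sigma\big).$$
Contraction with the logarithmic vector field along $D_i$ shows, over any base ring, that
\begin{equation}\label{cross}
K(\sigma,E)\hookrightarrow K(\sigma,E+D_i)\text{ is a quasi-isomorphism if }\langle\sigma,v_i\rangle-e_i-1\text{ is a unit}
\end{equation}
(see \cite[\S2]{EV}). For $x\in\R^k$ put $E_x=\sum\lfloor\langle x,v_i\rangle\rfloor D_i$. For rational $s$, the complex $K(s,E_s)$ computes $H^*(Y,s)$, and its naive filtration degenerates at the first page and gives the Hodge filtration \cite[\S3]{EV}.

\begin{dfn}
Fix a finite set $\cV\subset\Z^k\setminus\{0\}$ containing the non-zero $v_i$. We allow ourselves to enlarge it finitely many times. The hyperplanes $\langle x,v\rangle=l$, with $v\in\cV$ and $l\in\Z$, are the \emph{walls}. A point on no wall is \emph{regular}, and the components of the regular set are the \emph{chambers}. Let $R$ be the localization of $\C[\sigma]$ at all the forms $\langle\sigma,v\rangle-l$. A \emph{family} is a finitely generated $R$-module with an action of $\Z^k$ lifting the translations.
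\end{dfn}

\begin{prop}\label{fam}
Every family is a projective $R$-module. Kernels, images and cokernels of maps of families commute with specialization. The module $\cH^i(Y)=\mathbb H^i(Y,\Omega^\bullet_Y\otimes R,\nabla_\sigma)$ is a family, whose fibre at a regular rational point $s$ is $H^i(Y,s)$.
\end{prop}

\begin{proof}
The Fitting ideals of a family are invariant under $\Z^k$, whose orbits are Zariski dense. So they are $0$ or $R$, and the family is projective. It follows that short exact sequences of families split as modules, which gives the second claim. By \eqref{cross}, $\cH^i(Y)$ is computed by $K(\sigma,0)\otimes R$, so it is finitely generated. The action is multiplication by the monomials $f^\nu$, $\nu\in\Z^k$. Base change holds because all the $\cH^i(Y)$ are projective.
\end{proof}

Multiplication by $f^\nu$ identifies $K(\sigma+\nu,E_{x+\nu})$ with $K(\sigma,E_x)$. Up to this identification there are finitely many divisors $E_x$. So we can spread out $(\bar Y,D,f)$ over a finitely generated ring $R_0\subset\C$, smooth over $\Z$, such that all the groups $H^b(\Omega^a(\log D)(E_x))$ are free and commute with base change.

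\begin{prop}\label{free}
For regular $x$, the groups $\mathbb H^i(K(\sigma,E_x))$ are free over $R_0[\sigma]$, the naive filtration is by direct summands, and both commute with any base change.
\end{prop}

\begin{proof}
The first page of the spectral sequence is free. If a page is free and commutes with base change, its differential vanishes at every rational point of the chamber of $x$, and hence identically. So the spectral sequence degenerates.
\end{proof}

Fix $c$, write $H(\sigma,x)=\mathbb H^{2c}(K(\sigma,E_x))$, and let $F^c(\sigma,x)$ be the $c$-th step of its filtration. A vector $\sigma$ with entries in an $R_0$-algebra is \emph{admissible} on a ball $B\subset\R^k$ if $\langle\sigma,v\rangle-l$ is a unit for every wall $\langle x,v\rangle=l$ meeting $B$. In that case \eqref{cross} identifies all the $H(\sigma,x)$, for regular $x\in B$, with one module. The submodules $F^c(\sigma,x)$ of this module vary with $x$.

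\begin{rmk}\label{spread}
For a large prime $p$, let $\Bbbk_p$ be an algebraic closure of the function field of a component of $\Spec R_0/p$. Any given non-zero element of $R_0$ is non-zero in $\Bbbk_p$ for large $p$. Choose a lift $R_0\to W=W(\Bbbk_p)$. It is injective, and we extend it to an isomorphism of $\C$ with an algebraic closure of $W[1/p]$.

A subfamily $I\subseteq\cH^{2c}(Y)$ is described by finitely many matrices, which involve finitely many denominators. So, after enlarging $R_0$, it defines direct summands $I(\sigma,x)\subseteq H(\sigma,x)$ whenever $\sigma$ is admissible on the ball of a certain fixed radius around $x$. These are compatible with base change and with the identifications above.
\end{rmk}

\section{Homomorphisms between eigenspaces}\label{s2}

In this section $f:U\to T$ is proper and $U$ is smooth and connected of dimension $n$. We write $H(s)=H^{2c}(U,s)$ for $s\in\Q^k$. We use the decomposition theorem in the category of Hodge modules \cite{Sa}, and generic vanishing on tori \cite{GL,LMW}: for a perverse sheaf $P$ on $T$, the characters whose twist of $P$ has cohomology in a non-zero degree lie in finitely many translates of proper subtori. After enlarging $\cV$, the vanishing holds at all regular $s$ for any finite list of perverse sheaves.

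Put $P={}^p\!H^{2c}(Rf_*\C)$. It is semisimple, and $H(s)=H^0(T,P\otimes\cL_s)$ for regular $s$. Since $f$ is proper, all the $v_i$ are non-zero. So for regular $s$ the cohomology of $\cL_s$ on $U$ agrees with the cohomology with compact supports, and $H(s)$ is a semisimple representation of $\cG$. Its dimension $r$ does not depend on $s$.

For $\Theta\subseteq T$ closed, let $P_\Theta$ be the sum of the simple constituents of $P$ supported on $\Theta$. Let $V_\Theta(s)$ be the kernel of $H(s)\to H^{2c}(U\setminus f^{-1}\Theta,s)$.

\begin{lemma}\label{supp}
After enlarging $\cV$, for regular $s$ we have $V_\Theta(s)=H^0(T,P_\Theta\otimes\cL_s)$. Restriction identifies this space with the image of $H^{2c}_{f^{-1}\Theta}(U,s)$ in $H^{2c}(f^{-1}\Theta,s)$.
\end{lemma}

\begin{proof}
Let $\iota:\Theta\to T$ be the inclusion. If a simple constituent $P^\circ$ is not supported on $\Theta$, then $\iota^!P^\circ$ lies in perverse degrees $\ge1$. Generic vanishing gives $H^0_\Theta(T,P^\circ\otimes\cL_s)=0$. Both claims follow, since $P_\Theta$ is a summand supported on $\Theta$.
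\end{proof}

Now fix a splitting $T=T_1\times T_2$, with projection $\pi:T\to T_1$. Write $s=(s_1,s_2)$ and $f=(g,g')$. Choose the compactification of $U$ so that each coordinate of $f$ extends to a morphism to $\P^1$. It contains a relative compactification of $g$, whose boundary components have $v_i=(0,v_{i,2})$. For regular $s$, the local system $\cL_{(0,s_2)}$ has non-trivial monodromy around them. Hence $Rg_!\cL_{(0,s_2)}=Rg_*\cL_{(0,s_2)}$, and this complex is pure. As $\pi$ is affine, we get a semisimple perverse sheaf
\begin{equation}\label{dec}
R\pi_*(P\otimes\cL_{(0,s_2)})=\bigoplus_iP_i\otimes N_i,
\qquad H(s)=\bigoplus_iH_i(s_1)\otimes N_i .
\end{equation}
Here the $P_i$ are distinct simple perverse sheaves, depending on $s_2$, and $H_i(s_1)=H^0(T_1,P_i\otimes\cL_{s_1})$. The $P_i$ are complex Hodge modules and the $N_i$ are complex Hodge structures, compatibly with \eqref{dec} (see \cite[1.13]{De87}). We discard the $P_i$ of Euler characteristic zero, for which $H_i(s_1)=0$.

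A stratification of $T_1$ over whose strata $g$ is topologically locally trivial is adapted to \eqref{dec} for every $s_2$. So the punctual $P_i$ are supported in a finite set $\Sigma\subset T_1$ independent of $s_2$. Put $V(s)=V_{\pi^{-1}\Sigma}(s)$. A non-punctual $P_i$ has no $H^0$ with supports in $\Sigma$. Hence $V(s)$ is the sum of the terms of \eqref{dec} with $P_i$ punctual.

For regular points $s=(s_1,s_2)$ and $s'=(s_1',s_2)$ we define
$$I(s,s')=\bigoplus_{P_i\text{ not punctual}}\Hom(H_i(s_1'),H_i(s_1))\otimes\mathrm{id}_{N_i}\subseteq\Hom(H(s'),H(s)).$$
By duality and the K\"unneth formula, this is a subspace of the twisted cohomology of degree $2n$ of $U\times U$, for the parameter $(s_1,s_1',s_2)$ and the map
\begin{equation}\label{double}
U\times U\to T_1\times T_1\times T_2,\qquad(x,y)\mapsto\big(g(x),\,g(y)^{-1},\,g'(x)/g'(y)\big).
\end{equation}
We call this parameter regular when $s$ and $s'$ are. The filtration $F^n$ corresponds to $F^0$ on homomorphisms.

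\begin{prop}\label{Ifam}
After enlarging $\cV$, the spaces $I(s,s')$ are the fibres of a subfamily $I\subseteq\cH^{2n}(U\times U)$. They are stable under $\cG$, and conjugation takes $I(s,s')$ to $I(as,as')$.
\end{prop}

\begin{proof}
Let $\Pi=U\times_{T_1}U$. By Verdier duality (as in \cite[\S8.6]{CG}),
$$\End(Rg_*\cL_{(0,s_2)})=H^{2n}_\Pi(U\times U,\cL_s\boxtimes\cL_{-s}).$$
The right side is independent of $s_1$, because $\cL_{(s_1,0)}\boxtimes\cL_{(-s_1,0)}$ is canonically trivial along $\Pi$. This algebra acts on $H(s)$ by forgetting supports and taking a K\"unneth component, and it acts on $H(s')$ in the same way. By the decomposition theorem, it acts through a surjection onto $\prod\End(N_i)$. Hence $I(s,s')$ is the space of homomorphisms which commute with this algebra and vanish on $V(s')$.

All the spaces and maps in this description are eigenspaces of cohomology groups of Kummer covers and of natural maps between them. The independence of $s_1$ is \'etale excision. This gives the claims on $\cG$ and on conjugation.

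The same spaces and maps exist over $R$. Cohomology with supports in $\Pi$ is a family by its long exact sequence. Its independence of $\sigma_1$ is given by multiplication by $(g(x)/g(y))^{\sigma_1}$, a formal function along $\Pi$ whose coefficients are polynomials in $\sigma_1$. Duality is the pairing of $K(\sigma,E_x)$ with $K(-\sigma,E_{-x})$, where $E_x+E_{-x}=-D$. All these maps commute with translations, so Proposition \ref{fam} applies.
\end{proof}

We now show that the Hodge filtration moves on every piece of $I$. The Hodge \emph{index} of a class of type $(a,b)$ is $a$.

\begin{lemma}\label{two}
Fix $s_2$ and a non-punctual $P_i$. There are regular points $(s_1,s_2)$ and $(s_1',s_2)$ such that some Hodge index of $H_i(s_1)$ is smaller than some Hodge index of $H_i(s_1')$.
\end{lemma}

\begin{proof}
Choose a coordinate $t$ of $T_1$ which is not constant on the support of $P_i$. Twist $P_i$ by a generic torsion character of the other coordinates. As above, its direct image under $t$ is a semisimple perverse sheaf on $\Gm$, whose punctual summands lie in a finite set independent of the twist. If $\iota$ is the inclusion of a fibre of $t$ over this set, then $\iota^!P_i$ lies in perverse degrees $\ge1$. By generic vanishing on these fibres there is no punctual summand.

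So some summand is $j_*\mathbb V[1]$, where $\mathbb V$ is an irreducible polarized complex variation of Hodge structure on an open subset of $\Gm$, and $j_*\mathbb V$ has non-zero Euler characteristic on $\Gm$. It is enough to find two different indices in the groups $H^1(\P^1,j_*(\mathbb V\otimes\cL_\theta))$, with $\theta\in\Q$ generic.

Let $a\le b$ be the extreme Hodge indices of $\mathbb V$. Let $\mathcal F_\theta$ be the extension of $F^b$ inside the Deligne extension of $\mathbb V\otimes\cL_\theta$ with residues in $(-1,0]$. The sections of $\omega_{\P^1}\otimes\mathcal F_\theta$ are square integrable and inject into the classes of index $b+1$ \cite{Zu}. By Riemann--Roch,
$$\chi(\omega_{\P^1}\otimes\mathcal F_\theta)=\pardeg F^b-\rk F^b+\sum|\lambda|,$$
where $\lambda\in(-1,0]$ runs over the parabolic weights of $\mathcal F_\theta$ at all punctures. The parabolic degree is independent of $\theta$. As $\theta$ runs over $\R/\Z$, the contributions of $0$ and $\infty$ each have mean $\frac12\rk F^b$. So the mean value of $\chi$ is $\pardeg F^b$ plus the contribution of the punctures in $\Gm$.

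The bundle $F^b$ is a quotient of the stable Higgs bundle of $\mathbb V$. Hence $\pardeg F^b>0$ unless $F^b$ has full rank \cite{Si}. In the latter case $\mathbb V$ is unitary, and it has non-trivial monodromy at a point of $\Gm$ because its Euler characteristic is not zero. In both cases the mean is positive, so the index $b+1$ occurs for all rational $\theta$ in an interval. The same argument for the dual of $\mathbb V$ shows that the index $a$ occurs for all rational $\theta$ in another interval.
\end{proof}

\begin{prop}\label{move}
Fix $s_2$ as above. At the generic point $\sigma$ of the subspace $\sigma_2=s_2$, the intersection of $I$ with all the $F^n(\sigma,x)$, for $x$ regular with $x_2=s_2$, is zero.
\end{prop}

\begin{proof}
Let $\mathcal N$ be this intersection, taken over the ring $R/(\sigma_2-s_2)$. It is stable under translations in $(\sigma_1,\sigma_1')$. By the Riemann--Hilbert correspondence and \eqref{dec}, the restriction of $I$ is a direct sum of families indexed by the non-punctual $P_i$. The $i$-th one is the twisted de Rham cohomology of a simple $\mathcal D$-module $\mathcal P$ on $T_1\times T_1$, namely the exterior product of $P_i$ and the inverse image of its dual under inversion.

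At the generic point, this cohomology is the Mellin transform of $\mathcal P$ \cite{LS}. That is, it is the localization of $\Gamma(\mathcal P)$ at the non-zero polynomials in the invariant vector fields, and translations act as multiplication by monomials. A non-zero stable subspace of the localization meets the simple module $\Gamma(\mathcal P)$, so it is everything.

Suppose that $\mathcal N\neq0$. Then it projects onto some summand at the generic point, and hence at every point by Proposition \ref{fam}. At a regular rational point, $\mathcal N$ is contained in $F^0\Hom(H(s'),H(s))$, and the projection is a morphism of Hodge structures. So $\Hom(H_i(s_1'),H_i(s_1))$ has no negative Hodge index, for all regular $s,s'$. This contradicts Lemma \ref{two}.
\end{proof}

The next proposition passes from classes in $H(s)$ to classes in $I$.

\begin{prop}\label{pair}
Let $s^0,\dots,s^r$ be regular rational points with the same component $s_2$. Suppose that each $H(s^a)$ contains a motivated class outside $V(s^a)$. Then $I(s^a,s^b)$ contains a non-zero motivated class for some $a\neq b$.
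\end{prop}

\begin{proof}
Call these classes $z_a$. By semisimplicity there are invariant functionals $\lambda_a$ on $H(s^a)$ which vanish on $V(s^a)$ and satisfy $\lambda_a(z_a)=1$. Let $N'$ be the sum of the $N_i$ with $P_i$ not punctual, so that $\dim N'\le r$. We regard the components of $z_a$ and $\lambda_a$ as linear maps
$$\bigoplus H_i(s_1^a)^\vee\xrightarrow{\ z_a\ }N'\xrightarrow{\ \lambda_a\ }\bigoplus H_i(s_1^a)^\vee,$$
with the sums taken over the same $i$. The composite has trace $1$.

The functional $\psi\mapsto\lambda_a(\psi z_b)$ on $I(s^a,s^b)$ is invariant. If the conclusion fails, it is zero for all $a\ne b$ by semisimplicity. This means that $\lambda_a\circ z_b=0$ for $a\ne b$. Choose $q_a$ in the image of $z_a$ with $\lambda_a(q_a)\ne0$. Then $q_0,\dots,q_r$ are linearly independent in $N'$, which is impossible.
\end{proof}

\section{Frobenius and contiguity}\label{s3}

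In this section we show that the parameters carrying a motivated class leave holes at every scale. We return to the notation of Section \ref{s1}. Write $\R^k=M\times\R^{k_2}$, where $M$ is spanned by the first coordinates. Let $I\subseteq\cH^{2c}(Y)$ be a subfamily with the following two properties at every regular rational point $s$.
\begin{itemize}
\item[(a)] $I(s)$ is stable under $\cG$, and conjugation takes it to $I(as)$.
\item[(b)] At the generic point $\sigma$ of $\sigma_2=s_2$, the intersection of $I$ with the $F^c(\sigma,x)$, for regular $x\in s+M$, is zero.
\end{itemize}
Let $A(s)$ be the space of motivated classes in $I(s)$.

Fix real numbers $Q_j\to\infty$. A sequence is \emph{moderate} if it is bounded by $Q_j^C$ for some constant $C$. We consider affine subspaces $\fa_j=s_j+L_j$, with $s_j$ and $L_j$ rational, positive integers $e_j$ and primes $p_j$, satisfying the following conditions.
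\begin{itemize}
\item[(S1)] $L_j\cap\Z^k$ has a moderate basis, $e_j$ is moderate, and $e_js_j\in L_j+\Z^k$.
\item[(S2)] $L_j\subseteq M$, and each proper rational subspace of $M$ contains $L_j$ for only finitely many $j$.
\item[(S3)] $s_{j,2}$ tends to a point $y_2$ with algebraically independent coordinates.
\item[(S4)] $p_j\equiv1\pmod{e_j}$ and $\log p_j/\log Q_j\to\infty$.
\end{itemize}

\begin{prop}\label{holes}
For every $C$ there is a $C'$ such that the following holds for large $j$. Every ball of radius $p_j^{-C}$ in $\fa_j$ contains a ball of radius $p_j^{-C'}$ in which every rational point $s$ with denominator prime to $p_j$ is regular and has $A(s)=0$.
\end{prop}

We first study the moving filtration. Let $\cZ(x)$ be the closed subset $\{(\sigma,h):h\in F^c(\sigma,x)\}$ of the total space of $\cH^{2c}(Y)$ over $\Spec R$. For $G\subseteq\R^k$, let $\cZ(G)$ be the intersection of the $\cZ(x)$ with $x\in G$ regular. The total space is Noetherian, so $\cZ(G)=\cZ(G_0)$ for some finite set $G_0\subseteq G$ of regular points.

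\begin{lemma}\label{kron}
Let $\fb$ be a real affine subspace not contained in a wall, and $J$ the smallest rational subspace containing its direction. Then $\cZ(\fb)=\cZ(\fb+J)$.
\end{lemma}

\begin{proof}
Write $\cZ(\fb)=\cZ(G)$ with $G\subset\fb$ finite and regular. If $\nu\in J\cap\Z^k$ is close enough to the direction of $\fb$, every point of $G\pm\nu$ shares a chamber with a point of $\fb$. Hence $\cZ(\fb)$ is invariant under translation by $\nu$. By Kronecker's theorem, these $\nu$ generate a group $\Gamma$ such that $\fb+\Gamma$ is dense in $\fb+J$. So $\fb+\Gamma$ meets every chamber which $\fb+J$ meets.
\end{proof}

\begin{rmk}\label{rule}
By the Nullstellensatz, an inclusion $\cZ(G)\subseteq\cZ(x)$ with $G$ finite is expressed by finitely many identities with finitely many denominators. So there is a radius $\rho_1$ with the following property. For large $p$, for all $\nu\in\Z^k$, and for all $\sigma\in\Bbbk_p^k$ admissible on the ball $B(\nu,\rho_1)$,
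$$\bigcap_{x'\in G}F^c(\sigma,x'+\nu)\subseteq F^c(\sigma,x+\nu).$$
\end{rmk}

\begin{lemma}\label{delta}
Put $y=(0,y_2)$. There are a finite set $G_0\subset y+M$ of regular points, a radius $\rho_1$ and a non-zero $\Delta\in\Z[\sigma_2]$ with the following property. Let $p$ be large and $\nu\in M\cap\Z^k$. If $\sigma\in\F_p^k$ is admissible on $B(\nu,\rho_1)$ and $\Delta(\sigma_2)\neq0$, then over $\Bbbk_p$
$$I\cap\bigcap_{x\in G_0}F^c(\sigma,x+\nu)=0.$$
\end{lemma}

\begin{proof}
The projections of the chambers to $\R^{k_2}$ are open rational polyhedra. They form a locally finite collection, and $y_2$ is on the boundary of none of them. So $y+M$ meets the same chambers as $s+M$, for a regular rational $s$ with $s_2$ close to $y_2$.

By (b), the closed subset of $\Spec R$ over which $I\cap\cZ(y+M)$ is non-zero is proper. It is invariant under $M\cap\Z^k$, so it lies in the zero set of a non-zero $\Delta_1\in R_0[\sigma_2]$. Choose $G_0$ with $\cZ(G_0)=\cZ(y+M)$ and spread out as in Remark \ref{rule}. This gives the claim with $\Delta_1$ in place of $\Delta$. Finally, $R_0$ is generically finite over a polynomial ring $\Z[t]$. We take for $\Delta$ a non-zero coefficient in $t$ of the norm of $\Delta_1$, after clearing denominators.
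\end{proof}

Call a point \emph{deep} if its distance from every wall is at least $1/Q_j$. Put $\rho_j=p_j/4Q_j$, which eventually exceeds every moderate sequence. For large $j$, every ball of radius $\rho_j$ in $\fa_j$ contains deep points. Indeed, if $v\in\cV$ is orthogonal to $M$, then $\langle x,v\rangle$ stays away from $\Z$ by (S3). Otherwise, by (S2), it is equidistributed modulo $\Z$ on the torus $\fa_j/(L_j\cap\Z^k)$, which has moderate diameter.

\begin{lemma}\label{kill}
The following holds for large $j$. Let $x_j\in\fa_j$, and let $\sigma\in\F_{p_j}^k$ be admissible on $B(x_j,2\rho_j)$ with $\sigma_2\equiv s_{j,2}$. For every non-zero $h$ in the fibre of $I$ at $\sigma$ over $\Bbbk_{p_j}$, there is a deep point $x\in\fa_j\cap B(x_j,\rho_j)$ with $h\notin F^c(\sigma,x)$.
\end{lemma}

\begin{proof}
Suppose there are counterexamples $(x_j,\sigma_j,h_j)$ for infinitely many $j$. Fix a non-principal ultrafilter on these $j$. Limits, and the words ``almost all'', refer to it. Let $\Xi_j$ be the set of regular $x\in B(x_j,2\rho_j)$ with $h_j\in F^c(\sigma_j,x)$.

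Call a rational subspace $J\subseteq M$ \emph{good} if $b_j\in\Xi_j$ for almost all $j$, whenever the points $b_j\in\fa_j+J$ stay at moderate distance from $x_j$ and at distance bounded below from the walls. The subspace $0$ is good by assumption. We show that a good $J\ne M$ is strictly contained in another good subspace.

By (S2), for almost all $j$ there is a unit vector $w_j\in L_j+J$ orthogonal to $J$. Let $w$ be the limit, and let $J'\subseteq M$ be the smallest rational subspace containing $J+\R w$. Take points $b_j\in\fa_j+J'$ as in the definition. By (S1) and Cramer's rule, we can write $b_j=a_j+u_j$ with $a_j\in\fa_j$, $u_j\in J'$ and $|u_j|$ moderate. Choose $\nu_j\in\Z^k$ and $\nu_j'\in J'\cap\Z^k$ such that $a_j-\nu_j\to a$ and $u_j-\nu_j'\to u$. Then $a+u$ is regular. Since the walls are rational, $\fb=a+J+\R w$ is not contained in a wall.

A regular point $q=a+\xi+tw$ of $\fb$, with $\xi\in J$, is the limit of $a_j+\xi+tw_j-\nu_j$. As $J$ is good, $q+\nu_j\in\Xi_j$ for almost all $j$. By Lemma \ref{kron}, there is a finite regular set $G\subset\fb$ with $\cZ(G)=\cZ(a+J')$. Then $G+\nu_j\subset\Xi_j$ for almost all $j$. Moreover
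$$\cZ(G)\subseteq\cZ(G\pm\gamma)\quad\text{and}\quad\cZ(G)\subseteq\cZ(a+u)$$
for all $\gamma$ in a basis of $J'\cap\Z^k$. These are finitely many inclusions, so Remark \ref{rule} applies to all of them for almost all $j$. Applying the first ones along a lattice path of moderate length gives $G+\nu_j+\nu_j'\subset\Xi_j$. The last one then gives $a+u+\nu_j+\nu_j'\in\Xi_j$. This point lies in the chamber of $b_j$, so $J'$ is good.

It follows that $M$ is good. Choose $\nu_j\in M\cap\Z^k$ with $x_j-\nu_j$ bounded. By (S3), the points of $G_0+\nu_j$ share their chambers with points of $\fa_j+M$ that stay away from the walls. Hence $G_0+\nu_j\subset\Xi_j$ for almost all $j$. Also $\Delta(s_{j,2})$ is a non-zero rational number of moderate height, so it is a unit at $p_j$. Lemma \ref{delta} gives $h_j=0$, a contradiction.
\end{proof}

We now bring in Frobenius. Let $p>c$ be large and let $x\in\Z_{(p)}^k$ be regular. Then $px$ is regular too. By Lemma \ref{cris}, $A(x)$ is defined over $W[1/p]$, as the proof below makes explicit. Let $A(x)^\circ$ be its intersection with the lattice $H(x,x)$ over $W$, and let $\bar A(x)$ be the reduction of $A(x)^\circ$ modulo $p$. It is a subspace of $F^c(x,x)$ over $\Bbbk_p$, of the same dimension as $A(x)$.

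\begin{lemma}\label{frob}
Let $x_0$ be regular. There is a semilinear map over $\Bbbk_p$
$$\varphi:F^c(0,x_0)\to\mathbb H^{2c}(K(0,pE_{x_0}))$$
such that, for every $x\in p^{c+1}\Z_{(p)}^k$ in the chamber of $x_0$, the target is identified with $H(0,px)$ by \eqref{cross}, and $\varphi(\bar A(x))=\bar A(px)$.
\end{lemma}

\begin{proof}
Put $E=E_{x_0}$. For $\sigma\in\Z_p^k$, the bundle $\mathcal O(E)$ with the connection $\nabla_\sigma$ defines a logarithmic crystal, whose cohomology is computed by $K(\sigma,E)$ \cite[\S6]{Ka89}. If $f',f''$ are the two pull-backs of $f$ to a divided power thickening of the diagonal, the gluing of this crystal is that of $\mathcal O(E)$ multiplied by $\exp\langle\sigma,\log(f'/f'')\rangle$. Its Frobenius pull-back is the crystal attached to $(p\sigma,pE)$. So we have a semilinear map
$$\Phi:\mathbb H^{2c}(K(\sigma,E))\to\mathbb H^{2c}(K(p\sigma,pE)).$$
If $\sigma\equiv0\pmod{p^{c+1}}$, the exponential factor is $1$ modulo $p^{c+1}$. Hence the two crystals and $\Phi$, taken modulo $p^{c+1}$, do not depend on such a $\sigma$.

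Take $\sigma=x$. We have $pE\le E_{px}\le pE+(p-1)D$, so \eqref{cross} identifies the target with $H(px,px)$. By Proposition \ref{free}, the source and the target are free and commute with reduction. The submodule $F^c$ is the cohomology of the $c$-th divided power of the ideal of the thickenings. As $c<p$, Frobenius takes this ideal to multiples of $p^c$, so $\Phi(F^c)$ is divisible by $p^c$. The reduction $\varphi$ of $\Phi/p^c$ is therefore defined and independent of $x$.

Let $m$ be the order of $x$. Since $p\nmid m$, the normalization of $\bar Y$ in $Y_m$ is log smooth over $W$. A projective subdivision of its fan gives a smooth projective compactification of $Y_m$ over $W$ with relative normal crossings boundary \cite[10.4]{Ka94}. Multiplication by $f^x$ is a horizontal map from the pull-back of our crystal to the structure sheaf, compatible with Frobenius. So $\Phi$ agrees with the Frobenius of $H^{2c}_{\rm dR}(Y_m)$ on its eigenspaces.

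By (a), the sum of the $A(ax)$ over $a\in(\Z/m)^\times$ is spanned by rational motivated classes. By Lemma \ref{cris}, these are defined over $W[1/p]$, lie in $F^c$ and are fixed by $\Phi/p^c$. So the determinant of $\Phi/p^c$ on this sum is a unit. The operator preserves the lattice $\bigoplus A(ax)^\circ$, and hence is bijective on it. It takes $A(x)^\circ$ onto $A(px)^\circ$, as claimed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{holes}]
We drop the index $j$. By (S1) and (S4), each $p^i\fa$ is a translate $\fa+\nu$ with $\nu\in\Z^k$, and $-\nu_2=(1-p^i)s_2\equiv s_2\pmod p$. So, after translating by $\nu$, Lemma \ref{kill} applies to $\sigma=0$ and to balls centred on $p^i\fa$.

Let $B\subset\fa$ be a ball of radius $p^{-C}$, and fix an integer $i_0\ge\max(c,C)+1$. For $i\geq i_0$ we construct deep points $x_i\in p^i\fa$ and subspaces $\cW_i\subseteq F^c(0,x_i)$ over $\Bbbk_p$. Writing $B_i$ for the ball in $p^i\fa$ of centre $x_i$ and radius $1/2Q$, we require that $B_{i_0}\subseteq p^{i_0}B$, that $B_{i+1}\subseteq pB_i$, and that
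\begin{equation}\label{ind}
\bar A(x)\subseteq\cW_i\qquad\text{for all }x\in B_i\cap p^i\Z_{(p)}^k.
\end{equation}
We start with any deep $x_{i_0}$ for which $B_{i_0}\subseteq p^{i_0}B$, and with $\cW_{i_0}=F^c(0,x_{i_0})$.

Suppose that $x_i$ and $\cW_i$ are given. The ball $B(px_i,2\rho)$ meets no wall $\langle x,v\rangle=l$ with $p\mid l$, because $x_i$ is deep. So $\sigma=0$ is admissible on it, and all the $H(0,x)$ with $x$ in this ball are identified with the target of $\varphi$. Put $\cW'=\varphi(\cW_i)\cap I$. If $\cW'\ne0$, Lemma \ref{kill} gives a deep point $x_{i+1}\in p^{i+1}\fa\cap B(px_i,\rho)$ with $\cW'\not\subseteq F^c(0,x_{i+1})$. If $\cW'=0$, take any deep point in that set. Define
$$\cW_{i+1}=\cW'\cap F^c(0,x_{i+1}).$$
Then \eqref{ind} holds for $i+1$ by Lemma \ref{frob} and Remark \ref{spread}, and $\dim\cW_{i+1}<\dim\cW_i$ unless $\cW_i=0$.

So $\cW_i=0$ for some $i\le i_0+\rk\cH^{2c}(Y)$. The ball $p^{-i}B_i$ is contained in $B$ and has radius at least $p^{-i-1}$. If $s\in\Z_{(p)}^k$ lies in it, then $p^is$ is regular and $A(p^is)=0$. Hence $s$ is regular, and $A(s)=0$ by conjugation.
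\end{proof}

\section{Generic characters}\label{s4}

In this section we prove Theorem \ref{thmB}. A sequence $s_j\in\Q^k$ is \emph{generic} if, for every non-zero $v\in\Z^k$, we have $\langle s_j,v\rangle\notin\Z$ for large $j$. The prime $p$ must not divide the order $m$ of the character, so it may have to be as large as $\log m$. At the scale $1/p$ the conjugates need not be dense in the whole torus. The next lemma finds a subspace along which they are.

\begin{lemma}\label{scale}
Let $s_j$ be a generic sequence, with $k\geq1$, of orders $m_j$ modulo $\Z^k$. There are $Q_j\ge\log m_j$, $\kappa_j\to\infty$, non-zero rational subspaces $L_j$ and integers $e_j$ satisfying {\rm(S1)}, such that for large $j$:
\begin{itemize}
\item[(i)] $L_j$ is orthogonal to every $v\in\Z^k$ with $|v|\le Q_j$ and $\langle s_j,v\rangle\in\Z$;
\item[(ii)] every ball of radius $Q_j^{-\kappa_j}$ in $\fa_j=s_j+L_j$ contains a point congruent modulo $\Z^k$ to $as_j$, for some $a\in(\Z/m_j)^\times$.
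\end{itemize}
\end{lemma}

\begin{proof}
We drop the index $j$. The lattice $\Lambda=\{v\in\Z^k:\langle s,v\rangle\in\Z\}$ has index $m$, and $m\to\infty$. Choose $\beta\to\infty$ so slowly that $(\log m)^{k\beta^k}<m$. Among the $k+1$ numbers $Q=(\log m)^{\beta^i}$, $0\le i\le k$, there is one for which $(Q,Q^\beta]$ contains no successive minimum of $\Lambda$.

Let $L$ be the orthogonal of the vectors of $\Lambda$ of length at most $Q$. It is non-zero because $Q^k<m$. Let $e$ be the order of $s$ modulo $L+\Z^k$. Then (i) holds, and (S1) follows from Cramer's rule and Minkowski's theorem.

Let $H$ be the group of units $a\equiv1\pmod e$ in $\Z/m$. For $a\in H$, the point $as$ lies in the image of $\fa$ in $\R^k/\Z^k$. We compare the uniform measure on $Hs$ with the Haar probability measure on that image. Their Fourier coefficients agree at every $v$ orthogonal to $L$. At any other $v$, the Haar coefficient is zero. Let $q$ be the order of $\langle s,v\rangle$ in $\Q/\Z$. Then $qv\in\Lambda$, so $q|v|>Q^\beta$. The image of $H$ in $(\Z/q)^\times$ has index at most $e$. By Parseval's identity, the sum of a primitive additive character over a subgroup of $(\Z/q)^\times$ is at most $\sqrt q$ in absolute value. So the coefficient of $Hs$ at $v$ is
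\begin{equation}\label{weyl}
\ll eq^{-1/3}\le e\,Q^{-\beta/3}|v|^{1/3}.
\end{equation}

Put $\kappa=\beta/(4k+4)$ and $\delta=Q^{-\kappa}$. Take a standard smooth bump function $\psi$ of height one and radius $\delta$, centred at a point of $\fa$. Its Haar integral is at least $\delta^kQ^{-O(1)}$. Since $\sum|\hat\psi(v)||v|^{1/3}\ll\delta^{-1/3}$, its mean over $Hs$ differs from this by $O(eQ^{-\beta/3}\delta^{-1/3})$, which is smaller. So $Hs$ meets the support of $\psi$. Distinct integer translates of $\fa$ are at distance at least $Q^{-O(1)}$, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
We may assume that $U$ is connected, and we use the notation of Section \ref{s2}. Let $\Sigma_0$ be the union of the supports of the punctual constituents of $P$. If the theorem fails, there is a generic sequence $s_j$ such that $H(s_j)$ has a motivated class outside $V_{\Sigma_0}(s_j)$.

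\emph{Step 1: choice of a support.} By Lemma \ref{supp} and semisimplicity, after passing to a subsequence there is a constituent of $P$ with support $\Theta$ of positive dimension such that
\begin{equation}\label{bad}
V_\Theta(s_j)/V_{\Theta'}(s_j)\text{ contains a non-zero motivated class.}
\end{equation}
Here $\Theta'$ is the union of the supports strictly contained in $\Theta$. Let $T_\Theta$ be the smallest subtorus with a translate containing $\Theta$. Write $T=T_\Theta\times T'$ and $s_j=(s_j^\Theta,s_j')$.

The coordinates of $T'$ are constant on $\Theta$. By Lemma \ref{supp} and \'etale excision, \eqref{bad} does not depend on $s_j'$, as long as $s_j$ stays regular. So we may replace $s_j'$ by a generic sequence whose order grows as slowly as we like. We do this so that $s_j$ is still generic and the order of $s_j'$ is at most $\log m_j$.

Condition \eqref{bad} is also invariant under conjugation. The conjugates of a generic sequence become equidistributed in $\R^k/\Z^k$, by the first bound in \eqref{weyl} with $e=1$. So we may assume that $s_j$ tends to a point with algebraically independent coordinates.

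\emph{Step 2: choice of a projection.} Apply Lemma \ref{scale}. Let $M$ be a rational subspace of minimal dimension containing infinitely many $L_j$, and pass to that subsequence. After a change of basis, $M\cap\Z^k$ is the character group of the first factor of a splitting $T=T_1\times T_2$. Then (S1), (S2) and (S3) hold.

By part (i) of Lemma \ref{scale} and the bound on the order of $s_j'$, the non-zero space $M$ is spanned by characters of $T_\Theta$. So $\pi:T\to T_1$ is not constant on $\Theta$. By \eqref{bad} and Lemma \ref{supp}, for large $j$ every conjugate $s$ of $s_j$ has a motivated class in $H(s)$ outside $V(s)=V_{\pi^{-1}\Sigma}(s)$.

\emph{Step 3: choice of a prime.} Take a prime $q$ between $Q_j^{\sqrt{\kappa_j}}$ and $2Q_j^{\sqrt{\kappa_j}}$. There are $q-1$ invertible classes modulo $e_jq$ which are $1$ modulo $e_j$. By Linnik's theorem, each contains a prime of size $(e_jq)^{O(1)}$. At most $2Q_j$ of these primes divide $m_j$, and at most $q/2$ are smaller than $q/2$. So there is a prime $p_j\nmid m_j$ satisfying (S4), with
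$$\log p_j=O(\sqrt{\kappa_j}\log Q_j).$$

\emph{Step 4: conclusion.} We apply Section \ref{s3} to the map \eqref{double}, in degree $2n$, with the subspace $M\times M$ and the family $I$ of Section \ref{s2}. Properties (a) and (b) are Propositions \ref{Ifam} and \ref{move}. The affine subspaces
$$\{(s_1,s_1',s_2):(s_1,s_2),(s_1',s_2)\in\fa_j\}\cong\fa_j\times\fa_j$$
satisfy (S1)--(S4).

Start with $r+1$ unit balls $B_0,\dots,B_r$ in $\fa_j$. For each ordered pair $a\ne b$ in turn, use Proposition \ref{holes} to shrink $B_a$ and $B_b$. We arrive at balls of radius $p_j^{-O(1)}$ such that $I(s,s')$ has no non-zero motivated class whenever $s\in B_a$ and $s'\in B_b$ have denominators prime to $p_j$ and $a\ne b$.

For large $j$ this radius exceeds $Q_j^{-\kappa_j}$. By Lemma \ref{scale}, each $B_a$ contains a conjugate $s^a$ of $s_j$. These points have the same component $s_2$, and their denominators are prime to $p_j$. By Step 2 they satisfy the hypothesis of Proposition \ref{pair}. This is a contradiction.
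\end{proof}

\section{Exceptional characters}\label{s5}

In this final section we return to the covers $X_m$ of the introduction. We apply Theorem \ref{thmB} to one torsion coset at a time.

\begin{prop}\label{coset}
Let $\tau+S$ be a torsion coset of positive dimension. Outside finitely many smaller torsion cosets in $\tau+S$, the dimension of $\Mot^c(\alpha)$ is constant, and its classes are supported over a fixed divisor of the form given in Theorem \ref{thmA}.
\end{prop}

\begin{proof}
Let $D_\alpha$ be the union of the components of $D$ around which $\cL_\alpha$ has non-trivial monodromy. Then $\cL_\alpha$ extends to $X\setminus D_\alpha$. Since $D$ has normal crossings, restriction gives $H^{2c}(\alpha)\cong H^{2c}(X\setminus D_\alpha,\cL_\alpha)$.

Outside finitely many smaller cosets, $U^+=X\setminus D_\alpha$ does not depend on $\alpha\in\tau+S$. The local system $\cL_\tau$ extends to $U^+$. The monomials whose exponents lie in the subspace defining $S$ are units on $U^+$. They define a map to a torus $T'$, whose torsion characters are the elements of $S$.

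Let $U'\to U^+$ be the cyclic \'etale cover defined by $\cL_\tau$, with its map $f':U'\to T'$. Choose an equivariant smooth relative compactification $\bar f:\bar U\to T'$. For $\beta\in S$, the space $H^{2c}(\tau+\beta)$ is a fixed eigenspace of the deck group in $H^{2c}(U',\beta)$. The motivated classes of $H^{2c}(U',\beta)$ are restrictions from $\bar U$. By Theorem \ref{thmB}, for generic $\beta$ they lie in the image of $V_{\Sigma_0}(\beta)$. Each fibre of $f'$ lies over a level set of a non-trivial monomial, so the claim on supports follows.

By Lemma \ref{supp}, restriction to the fibres identifies $V_{\Sigma_0}(\beta)$ with
$$\bigoplus_{t\in\Sigma_0}(P_{\Sigma_0})_t\otimes(\cL_\beta)_t .$$
Here $(P_{\Sigma_0})_t\subseteq H^{2c}(\bar f^{-1}(t))$ is a representation of $\cG$ and of the deck group, and it is independent of $\beta$. The restriction to $U'$ is induced by a morphism of perverse sheaves $P_{\Sigma_0}\to{}^p\!H^{2c}(Rf'_*\C)$. By generic vanishing, for generic $\beta$ its kernel on cohomology is given by the stalks of the kernel of this morphism. So the image of $V_{\Sigma_0}(\beta)$ is a representation of both groups whose isomorphism class is independent of $\beta$. Hence $\dim\Mot^c(\tau+\beta)$ is constant for generic $\beta$.
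\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Apply Proposition \ref{coset} to $(\Q/\Z)^k$, then to each of the smaller cosets it produces, and so on. The dimension drops at each step, so only finitely many cosets appear. Let $\cE$ be the set of those of dimension zero, and let $Z$ be the union of the divisors obtained. This proves (i). An intersection of torsion cosets is a finite disjoint union of torsion cosets, so (ii) follows by inclusion and exclusion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
Let $N$ be a common multiple of the orders of the exceptional characters, for all $c\le\dim X$. The projectors of the deck group preserve algebraic and motivated classes. Project such a class on $X_m$ onto the characters killed by $N$. This component is pulled back from $X_{\gcd(m,N)}$, and the rest is supported over a fixed divisor by Theorem \ref{thmA}.

A coset $\tau+S$ contains $m^{\dim S}$ points killed by $m$ if the order of $\tau$ modulo $S$ divides $m$, and none otherwise. This gives the formula. For $c=1$ the motivated classes are the divisor classes, by the Lefschetz $(1,1)$ theorem.
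\end{proof}

\begin{proof}[Proof of Corollary \ref{corD}]
Consider a Hodge class of degree four on $X_m$ which is supported on a divisor, and pull it back to a resolution. By \cite[8.2.8]{De74} and the semisimplicity of polarized Hodge structures, it is the Gysin image of a Hodge class of degree two on a resolution of a divisor. So it is algebraic, and the first claim follows from Corollary \ref{corC}.

For the second claim we may assume that $B=\{\infty,b_1,\dots,b_l\}$ with $l\ge1$. Let $C_m$ be the Kummer cover of $\P^1$ for the functions $x-b_a$. An abelian cover $C$ of degree $m$ branched only over $B$ is a quotient of $C_m$. The product $C_m^4$ is the Kummer cover of $X=(\P^1)^4$ for the $4l$ functions pulled back from the factors. Let $N_B$ be the integer $N$ of this tower.

All Hodge classes on $C_m^4$ are motivated \cite[Th\'eor\`eme 0.6.2]{An}, and all classes on $X$ are algebraic. So, if $\gcd(m,N_B)=1$, every Hodge class in $H^4(C_m^4,\Q)$ is algebraic. If $A$ is a power of the Jacobian of $C$, then $H^4(A)=\bigwedge^4H^1(A)$ is the image of a sum of copies of $H^4(C_m^4)$ under algebraic correspondences. Hodge classes lift along this surjection, and hence are algebraic.
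\end{proof}

\begin{thebibliography}{LMW}\small
\bibitem[An]{An} Y. Andr\'e, Pour une th\'eorie inconditionnelle des motifs, \emph{Publ. Math. IH\'ES} 83 (1996).
\bibitem[Ao]{Ao} N. Aoki, On some arithmetic problems related to the Hodge cycles on the Fermat varieties, \emph{Math. Ann.} 266 (1983).
\bibitem[Bu]{Bu} N. Budur, Unitary local systems, multiplier ideals, and polynomial periodicity of Hodge numbers, \emph{Adv. Math.} 221 (2009).
\bibitem[CG]{CG} N. Chriss and V. Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.
\bibitem[De74]{De74} P. Deligne, Th\'eorie de Hodge III, \emph{Publ. Math. IH\'ES} 44 (1974).
\bibitem[De87]{De87} P. Deligne, Un th\'eor\`eme de finitude pour la monodromie, in \emph{Discrete groups in geometry and analysis}, Birkh\"auser, 1987.
\bibitem[Dw]{Dw} B. Dwork, On the Boyarsky principle, \emph{Amer. J. Math.} 105 (1983).
\bibitem[El]{El} J. Ellenberg, Selmer groups and Mordell--Weil groups of elliptic curves over towers of function fields, \emph{Compos. Math.} 142 (2006).
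\bibitem[EV]{EV} H. Esnault and E. Viehweg, \emph{Lectures on vanishing theorems}, Birkh\"auser, 1992.
\bibitem[Fa]{Fa} L. Fastenberg, Mordell--Weil groups in procyclic extensions of a function field, \emph{Duke Math. J.} 89 (1997).
\bibitem[GL]{GL} O. Gabber and F. Loeser, Faisceaux pervers $\ell$-adiques sur un tore, \emph{Duke Math. J.} 83 (1996).
\bibitem[HM]{HM} A. Huber and S. M\"uller-Stach, \emph{Periods and Nori motives}, Springer, 2017.
\bibitem[Ka89]{Ka89} K. Kato, Logarithmic structures of Fontaine--Illusie, in \emph{Algebraic analysis, geometry, and number theory}, Johns Hopkins, 1989.
\bibitem[Ka94]{Ka94} K. Kato, Toric singularities, \emph{Amer. J. Math.} 116 (1994).
\bibitem[LMW]{LMW} Y. Liu, L. Maxim and B. Wang, Perverse sheaves on semi-abelian varieties, arXiv:1804.05014.
\bibitem[LS]{LS} F. Loeser and C. Sabbah, \'Equations aux diff\'erences finies et d\'eterminants d'int\'egrales de fonctions multiformes, \emph{Comment. Math. Helv.} 66 (1991).
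\bibitem[MW]{MW} \emph{Mordell--Weil groups over unramified abelian extensions of function fields}, arXiv:2612.22835.
\bibitem[OA1]{OA1} OpenAI, The rational Hodge conjecture for CM abelian varieties, preprint, 2026.
\bibitem[OA2]{OA2} OpenAI, Abelian covers, Gale correspondences, and the Hodge conjecture for powers, preprint, 2026.
\bibitem[PV]{PV} M. Pastrana and R. Villaflor, Hodge cycles of Klein hypersurfaces, arXiv:2611.29763.
\bibitem[Ra]{Ra} M. Raynaud, Courbes sur une vari\'et\'e ab\'elienne et points de torsion, \emph{Invent. Math.} 71 (1983).
\bibitem[Sa]{Sa} M. Saito, Mixed Hodge modules, \emph{Publ. RIMS} 26 (1990).
\bibitem[SA]{SA} P. Sarnak and S. Adams, Betti numbers of congruence groups, \emph{Israel J. Math.} 88 (1994).
\bibitem[Sh79]{Sh79} T. Shioda, The Hodge conjecture for Fermat varieties, \emph{Math. Ann.} 245 (1979).
\bibitem[Sh86]{Sh86} T. Shioda, An explicit algorithm for computing the Picard number of certain algebraic surfaces, \emph{Amer. J. Math.} 108 (1986).
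\bibitem[Si]{Si} C. Simpson, Harmonic bundles on noncompact curves, \emph{J. Amer. Math. Soc.} 3 (1990).
\bibitem[St]{St} P. Stiller, The Picard numbers of elliptic surfaces with many symmetries, \emph{Pacific J. Math.} 128 (1987).
\bibitem[Ts]{Ts} T. Tsuji, Semi-stable conjecture of Fontaine--Jannsen: a survey, \emph{Ast\'erisque} 279 (2002).
\bibitem[Ul]{Ul} D. Ulmer, Jacobi sums, Fermat Jacobians, and ranks of abelian varieties over towers of function fields, arXiv:math/0609716.
\bibitem[Zu]{Zu} S. Zucker, Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric, \emph{Ann. of Math.} 109 (1979).
\end{thebibliography}

\end{document}
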